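\documentclass{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{convention}[lemma]{Convention}
\newtheorem{remark}[lemma]{Remark}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\E{\mathbb E}\def\P{\mathbb P}
\def\B{\mathbb B}\def\G{\mathcal G}\def\W{\mathcal W}\def\CC{\mathcal C}
\def\dd{\mathrm d}\def\n{\mathbf n}\def\1{\mathbf 1}
\def\<{\langle}\def\>{\rangle}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\cum}{cum}\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\var}{Var}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Functional limit theorems for the magnetisation\\ of the Villain model}
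\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We identify the scaling limit of the magnetisation of the Villain model on $\Z^d$, $d\ge3$, at fixed low temperature. In dimension three the limit is not Gaussian. It is a negative multiple of the Wick square of the free field that describes the transverse spins. Bleher and Major found this behaviour in Dyson's hierarchical model and predicted it for translation invariant ferromagnets. For $d\ge4$ the limit is a white noise independent of the free field, with a logarithmic correction to the scaling when $d=4$. The convergence is joint, and it holds for all moments and in H\"older norms. As an application we prove the square root law $m(h)-m(0)\sim c\sqrt h$ for the three dimensional model in a weak magnetic field, with the constant given by spin wave theory.
\end{abstract}

{\scriptsize\textit{keywords:} Villain model, continuous symmetry, long range dependence, Hermite rank, non-central limit theorem, Rosenblatt field, Goldstone singularity}

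\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

We are concerned with the fluctuations of a ferromagnet whose continuous symmetry is broken. Let $(\cos\theta_x,\sin\theta_x)$, $x\in\Z^d$, $d\ge3$, be planar spins with mean $(m,0)$, where $m>0$. The problem is to find the normalisation and the joint limit, as $L\to\infty$, of the transverse and longitudinal block spins
\begin{equation}\label{blocks}
\sum_x f(x/L)\sin\theta_x,\qquad \sum_x f(x/L)(\cos\theta_x-m).
\end{equation}

If $\theta$ were a Gaussian free field, the answer would be read off from the Hermite ranks of $\sin$ and $\cos$, which are $1$ and $2$. The correlations of the free field decay like $|x|^{2-d}$, and their square is summable only if $d\ge5$. In that range the second sum would satisfy a central limit theorem \cite{BrM}. For $d=3$ it would have a limit in the second Wiener chaos, a Rosenblatt field \cite{DM}.

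A ferromagnet is not a function of a free field, but Bleher and Major showed that the same alternatives occur in Dyson's hierarchical vector valued model at low temperature. Depending on a parameter which plays the role of the dimension, the longitudinal limit is Gaussian \cite{BM84} or non-Gaussian \cite{BM88}, with a marginal case in between \cite{BM89}. They predicted the corresponding behaviour for translation invariant models, see \cite{BM87,BM88}. According to this prediction, a short range ferromagnet in three dimensions has a non-Gaussian self-similar limit on a whole interval of temperatures.

For translation invariant models, long range order is due to Fr\"ohlich, Simon and Spencer \cite{FSS}. Bounds on two-point functions were obtained in \cite{DN,BFLLS}, and by multiscale analysis in \cite{BO}. Gaussian limits in regimes where the temperature tends to zero are given in \cite{NW18,GO}. For the Villain model at fixed low temperature, Dario and Wu \cite{DW24}, building on \cite{FS}, found the asymptotics of the transverse two-point function and pointed out that a free field limit is within reach of their method. In \cite{DW25} they estimate the longitudinal two-point function, with nearly sharp bounds for $d=3$. These two papers are the closest to ours. They do not identify the limiting law of the second sum in (\ref{blocks}).

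We prove the prediction of Bleher and Major for the Villain model, in every dimension $d\ge3$. The plan comes from the work of Gehringer and Li \cite{GL} on vectors of functionals of the fractional Ornstein--Uhlenbeck process. There the components of low rank are replaced by their leading chaos, so that they converge together to multiple integrals of a single noise. Vanishing contractions make the other components independent of them, and moment bounds give convergence in H\"older norms. In our setting there is no chaos expansion. We replace it by an approximate Wick formula, Proposition~\ref{wick}, in which $\E F^{(q)}(\theta_0)/q!$ takes the place of the $q$-th Hermite coefficient of $F$.

\textit{Application.} Spin wave theory predicts that in three dimensions the magnetisation grows like the square root of an applied field $h$. This goes back to Holstein and Primakoff \cite{HP}, see also \cite{PP}. For the plane rotator, Lebowitz and Penrose \cite{LP} proved a lower bound of the predicted order. On the scale $L\approx h^{-1/2}$ the field acts as an exponential tilt of the Rosenblatt limit, and from this we obtain the exact asymptotics for the Villain model.

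\subsection*{Main results}

For a cube $\Lambda\subset\Z^d$ and $\beta>0$, the Villain measure $\P_\Lambda$ is the law of angles $\theta_x\in\R/2\pi\Z$, equal to $0$ outside $\Lambda$, with density proportional to
\[
\prod_{\{x,y\}}\ \sum_{n\in\Z}\exp\Big(-\frac\beta2(\theta_x-\theta_y+2\pi n)^2\Big).
\]
The product is over the nearest neighbour edges meeting $\Lambda$. We write $\P=\P_{\Z^d}$ for the limit as $\Lambda\uparrow\Z^d$, and $m=\E\cos\theta_0$. If the density is multiplied by $\exp(h\sum_x\cos\theta_x)$ with $h\ge0$, the limit of the mean of $\cos\theta_0$ is denoted by $m(h)$.

\begin{convention}
We fix real trigonometric polynomials $F_1,\dots,F_N$, each odd or even. We put $q_j=1$ if $F_j$ is odd, $q_j=2$ if it is even, and $c_j=\E F_j^{(q_j)}(\theta_0)$. Thus $c_j=m$ for the sine and $c_j=-m$ for the cosine. A test function is a bounded measurable $f:\R^d\to\R$ with compact support, and $f_L(x)$ is its mean over the cube of side $1/L$ centred at $x/L$.
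\end{convention}

For integers $L\ge2$ set
\[
X_j^L(f)=\frac1{\alpha_{q_j}(L)}\sum_xf_L(x)\big(F_j(\theta_x)-\E F_j(\theta_x)\big),
\]
where
\[
\alpha_1(L)=L^{(d+2)/2},\qquad
\alpha_2(L)=\begin{cases}L^2,&d=3,\\ L^2\sqrt{\log L},&d=4,\\ L^{d/2},&d\ge5.\end{cases}
\]
Let $H_1=\frac12+\frac1d$. Let $H_2=\frac23$ if $d=3$ and $H_2=\frac12$ otherwise. Finally, let $\Phi$ be the centred Gaussian field on $\R^d$ with covariance $(-\Delta)^{-1}$.

\begin{main}\label{A}
For every $d\ge3$ there is $\beta_0$ such that the following holds for each $\beta\ge\beta_0$, with a positive constant $\kappa=\beta^{-1}+O(e^{-c\beta})$.
\begin{enumerate}
\item Any finite family of the variables $X_j^L(f)$ converges jointly, in law and in the sense of moments. If $F_j$ is odd, the limit is $X_j(f)=c_j\sqrt\kappa\,\Phi(f)$. If $F_j$ is even, it is
\[
X_j(f)=\begin{cases}
\frac12c_j\kappa\,\wick{\Phi^2}(f),&d=3,\\[2pt]
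\frac1{4\pi}c_j\kappa\,\xi(f),&d=4,\\[2pt]
\xi_j(f),&d\ge5.\end{cases}
\]
Here $\xi$ is a standard white noise, the $\xi_j$ are jointly Gaussian and centred with
\[
\E\,\xi_i(f)\xi_j(g)=\sum_x\cov\big(F_i(\theta_0),F_j(\theta_x)\big)\int fg,
\]
and these noises are independent of $\Phi$. The series converges absolutely.
\item The processes $t\mapsto X_j^L(\1_{[0,t_1]\times\dots\times[0,t_d]})$ converge jointly in law in $\prod_jC^{\gamma_j}([0,1]^d)$ whenever $0<\gamma_j<H_{q_j}$.
\item If $d=3$, part 1 remains true when $X_j^L$ is defined and centred under $\P_{\Lambda_L}$, where $\Lambda_L=\{|x|_\infty<L\}$, and $\Phi$ is the Dirichlet free field of $\B=(-1,1)^3$. The constants $c_j$ and $\kappa$ are unchanged.
\end{enumerate}
\end{main}

\begin{remark}
For $d=3$ the block spins (\ref{blocks}), divided by $L^{5/2}$ and $L^2$, therefore converge to
\[
\Big(m\sqrt\kappa\,\Phi(f),\ -\tfrac12m\kappa\,\wick{\Phi^2}(f)\Big).
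\]
The second component has a strictly negative third cumulant if $f\ge0$ is nonzero. The limit for the cosine is non-degenerate also when $d\ge5$, as all its covariances are non-negative. Our proofs use low temperature and the Villain form of the interaction. They do not cover the cosine interaction or spins with more than two components.
\end{remark}

\begin{main}\label{B}
Let $d=3$ and $\beta\ge\beta_0$. Then
\[
\lim_{h\downarrow0}\frac{m(h)-m}{\sqrt h}=\frac{(m\kappa)^{3/2}}{8\pi}.
\]
\end{main}

Both theorems rest on one estimate, which we state here and prove in the Appendix. Write $\<x\>=1+|x|$. Let $G_\Lambda$ be the Dirichlet Green function of the lattice Laplacian, and $G=G_{\Z^d}$. Given points $x_1,\dots,x_n$, not necessarily distinct, and $A\subset[n]=\{1,\dots,n\}$, put
\[
\rho_j=\min_{i\ne j}\<x_i-x_j\>,\qquad r_A=\max_{i,j\in A}\<x_i-x_j\>.
\]
The following exponents are fixed throughout:
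\[
s_1=\frac{d-2}2,\qquad s_2=\min\Big(d-2,\frac d2\Big),\qquad\delta=\frac1{16d^3}.
\]

\begin{proposition}[Approximate Wick formula]\label{wick}
Let $\beta\ge\beta_0$, let $\Lambda$ be a cube or $\Z^d$, and let $x_1,\dots,x_n\in\Lambda$. For $k\in\Z^n$ the expectation below is positive, so there is a unique decomposition
\[
\log\E_\Lambda\exp\Big(i\sum_jk_j\theta_{x_j}\Big)=\sum_{\emptyset\ne A\subset[n]}\ \sum_{E\subset A}w_{A,E}(k)
\]
in which $w_{A,E}$ depends only on $(k_j)_{j\in A}$, vanishes if one of these variables does, is even in $k_j$ for $j\in E$ and is odd in $k_j$ for $j\in A\setminus E$. The following estimates hold with constants depending only on $d,\beta,n$ and $k$.
\begin{enumerate}
\item[(i)] For $x\in\Lambda$ and $k\in\Z$,
\[
\log\frac{\E_\Lambda e^{ik\theta_x}}{\E e^{ik\theta_0}}=\frac{\kappa k^2}2(G-G_\Lambda)(x,x)+O\big(\dist(x,\Lambda^c)^{2-d-\delta}\big).
\]
\item[(ii)] If $A=\{i,j\}$, then $w_{A,\emptyset}(k)=-\kappa k_ik_jG_\Lambda(x_i,x_j)+O(r_A^{2-d-\delta})$.
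\item[(iii)] In all other cases with $|A|\ge2$,
\begin{equation}\label{remainder}
|w_{A,E}(k)|\lesssim r_A^{-\delta}\prod_{j\in A\setminus E}\rho_j^{-s_1}\prod_{j\in E}\rho_j^{-s_2}.
\end{equation}
\end{enumerate}
\end{proposition}

For $\Lambda=\Z^d$, part (ii) is in substance the theorem of \cite{DW24}. We need it up to the boundary of a cube, and give an independent proof.

\section{Preliminaries}

\subsection{The free field and its Wick square}

Let $\Psi$ be a centred Gaussian field with covariance operator $\G$, and consider $n\ge2$ variables of the form $\Psi(f_j)$ or $\wick{\Psi^2}(f_j)$. By the diagram formula, their joint cumulant is a universal linear combination, over orderings of the $f_j$, of
\begin{equation}\label{diagrams}
\tr(f_1\G f_2\G\cdots f_n\G)\qquad\text{or}\qquad\<f_1,\G f_2\G\cdots\G f_n\>.
\end{equation}
The first form, a cycle, occurs if all the variables are quadratic. The second, a path, occurs if exactly two are linear, and these two stand at its ends. In the other cases the cumulant is zero. Such variables have finite exponential moments near the origin, so their joint laws are determined by their moments.

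Let $d=3$, let $O$ be $\R^3$ or $\B$, and let $\Phi$ have as covariance the Dirichlet Green function $\G_O$. This kernel is locally square integrable, so $\wick{\Phi^2}(f)$ is well defined. Let $\G_{O,\mu}$ be the Dirichlet Green function of $-\Delta+\mu^2\1_\B$ in $O$. Diagonalising $\1_\B\G_O\1_\B$ gives the usual formula for a change of mass: if $f$ is supported in $\B$, then
\begin{equation}\label{tilt}
\frac{\E\big[\wick{\Phi^2}(f)\,e^{-\frac12\mu^2\wick{\Phi^2}(\1_\B)}\big]}{\E\,e^{-\frac12\mu^2\wick{\Phi^2}(\1_\B)}}=-\int f(u)\,(\G_O-\G_{O,\mu})(u,u)\,du.
\end{equation}
Moreover, uniformly in $\mu>0$ and $u\in\frac12\B$,
\begin{equation}\label{mass}
(\G_{\R^3}-\G_{O,\mu})(u,u)=\int_0^\infty\frac{1-e^{-\mu^2t}}{(4\pi t)^{3/2}}\,dt+O(1)=\frac\mu{4\pi}+O(1).
\end{equation}
This follows from the Feynman--Kac formula, in which the Brownian bridges that leave $\B$ contribute at most $(\G_{\R^3}-\G_\B)(u,u)$.

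\subsection{The Villain model}\label{villain}

The Villain model is a limit of ferromagnetic plane rotator models on graphs with subdivided edges, see \cite{NW19,AHPS}. It inherits two properties from them.

The first is the inequality of Ginibre \cite{Gin}. In the presence of a weight $\exp(\sum_xh_x\cos\theta_x)$ with $h_x\ge0$, the variables $\cos(\sum_xk_x\theta_x)$, $k_x\in\Z$, have non-negative covariances. Their means increase with each $h_x$ and decrease as $\Lambda$ grows. In particular $\P$ and $m(h)$ exist and are translation invariant.

The second is the Lee--Yang theorem \cite{DN,LS}. If $g\ge0$ has finite support and $\Lambda$ is a cube or $\Z^d$, then
\begin{equation}\label{LY}
\E_\Lambda\exp\Big(z\sum_xg(x)\cos\theta_x\Big)\ne0\qquad\text{for }\operatorname{Re}z>0.
\end{equation}
For the rotator models the boundary condition acts as a positive field, and the absence of zeros passes to the limits by Hurwitz's theorem.

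\section{Application: the square root law}

To tilt the limit in Theorem~\ref{A} we need exponential moments. They follow from (\ref{LY}) by a reflection argument, which we take from Michelen and Sahasrabudhe \cite{MS}.

\begin{lemma}\label{exp}
Let $X$ be bounded and centred, with $\E e^{zX}\ne0$ for $\operatorname{Re}z>0$. Then for all $t>0$,
\[
\log\E e^{tX}\le\max\big(1,(e^8t\|X\|_{L^2})^4\big).
\]
\end{lemma}

\begin{proof}
Assume $X\neq0$. Let $\varphi(z)=\log\E e^{zX}$ and $u=\operatorname{Re}\varphi$ on the right half plane. Since $\varphi$ increases on $[0,\infty)$, we have $u(z)\le u(\operatorname{Re}z)\le u(|z|)$. The harmonic function $\|X\|_\infty\operatorname{Re}z-u$ is non-negative, so $u=O(1+|z|)$ in every smaller sector.

Fix $0<\vartheta<\pi/4$. The harmonic function $u(z)-u(e^{2i\vartheta}\bar z)$ is non-negative on the positive axis and vanishes on the ray $\arg z=\vartheta$. By the Phragm\'en--Lindel\"of principle it is non-negative in between. Hence the angular derivative of $u$ is non-positive on that ray, that is, $\operatorname{Im}(z\varphi'(z))\ge0$.

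As a function of $z^4$, the quantity $z\varphi'(z)$ thus has non-negative imaginary part on the upper half plane and is non-negative on $(0,\infty)$. Such a function is concave on $(0,\infty)$, by \cite[Theorem 6.2]{SSV}. So $\varphi'(t)/t^3$ is non-increasing, and $\varphi(st)\le s^4\varphi(t)$ for $s\ge1$. Choose $t_0$ with $\varphi(t_0)=1$. Then $\varphi(2t_0)\le16$, and
\[
1\le\E(e^{t_0X}-1)\le t_0\E\big(|X|e^{t_0X}\big)\le e^8t_0\|X\|_{L^2}.
\]
The claim follows from $\varphi(t)\le\max(1,(t/t_0)^4)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Fix $\tau>0$ and put $L=\lceil\sqrt{\tau/h}\rceil$, so that $hL^2\to\tau$. Let $(\Lambda,O)$ be either $(\Z^3,\R^3)$ or $(\Lambda_L,\B)$. Let $X^L$ be the field associated with the cosine under $\P_\Lambda$, and let $\E_\Lambda^h$ be the expectation under $\P_\Lambda$ tilted by $\exp(hL^2X^L(\1_\B))$. This tilt is a magnetic field with values in $[0,h]$ which equals $h$ on $\Lambda_L$. By Ginibre's inequality,
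\begin{equation}\label{sandwich}
\E^h_{\Z^3}\cos\theta_x\le m(h)\le\E^h_{\Lambda_L}\cos\theta_x.
\end{equation}
Let $f$ be the indicator of $\frac12\B$, whose integral is one. Then
\[
L^{-2}\sum_xf_L(x)(\E_\Lambda^h\cos\theta_x-m)=L^{-2}\sum_xf_L(x)(\E_\Lambda\cos\theta_x-m)+\E_\Lambda^hX^L(f).
\]
By Proposition~\ref{wick}(i) and the convergence of lattice Green functions, the first term on the right tends to $\frac12m\kappa\int f(u)(\G_{\R^3}-\G_O)(u,u)\,du$. For the second term we use Theorem~\ref{A}, with uniform integrability provided by (\ref{LY}) and Lemma~\ref{exp}. By (\ref{tilt}) it tends to $\frac12m\kappa\int f(u)(\G_O-\G_{O,\mu})(u,u)\,du$, where $\mu^2=\tau m\kappa$.

By (\ref{mass}), for both choices of $\Lambda$ the sum of these limits is
\[
\frac{(m\kappa)^{3/2}}{8\pi}\sqrt\tau+O(1),
\]
with an error bounded uniformly in $\tau$. By (\ref{sandwich}), the upper and lower limits of $L(m(h)-m)$ have the same form. We divide by $\sqrt\tau$ and let $\tau\to\infty$.
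\end{proof}

\section{Proof of Theorem A}

We begin by reducing the cumulants to those of Wick powers of a free field. We then sum the errors over the positions and identify the limits. The list $F_1,\dots,F_n$ may now contain repetitions, and we call $j$ odd or even according to the parity of $F_j$.

\subsection{Preliminary lemmas}

Let $\phi$ be the centred Gaussian field with covariance $G_\Lambda$. For $n\ge2$ define
\begin{gather*}
\mathcal K=\cum_\Lambda\big(F_1(\theta_{x_1}),\dots,F_n(\theta_{x_n})\big),\qquad P=\prod_j\rho_j^{-s_{q_j}},\\
\mathcal K_0=\cum\big(\wick{\phi_{x_1}^{q_1}},\dots,\wick{\phi_{x_n}^{q_n}}\big)\prod_j\frac{\kappa^{q_j/2}}{q_j!}\E_\Lambda F_j^{(q_j)}(\theta_{x_j}).
\end{gather*}

\begin{lemma}[Reduction]\label{reduction}
We have $|\mathcal K|\lesssim P$ and $|\mathcal K-\mathcal K_0|\lesssim P\sum_j\rho_j^{-\delta}$. If $d\ge5$, then in addition $|\mathcal K|\lesssim Pr_{[n]}^{-\delta}$ when all indices are even, and $|\mathcal K|\lesssim P\sum_{j\text{ odd}}\rho_j^{-\delta}$ when both parities occur.
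\end{lemma}

\begin{proof}
Put $V_j=e^{ik_j\theta_{x_j}}$. For $B\subset[n]$,
\[
\E_\Lambda\prod_{j\in B}V_j=\prod_{j\in B}\E_\Lambda V_j\cdot\exp\Big(\sum_{A\subset B,\,|A|\ge2}\ \sum_{E\subset A}w_{A,E}\Big).
\]
Split each $w_{\{j,l\},\emptyset}$ into the \emph{line} $\kappa(ik_j)(ik_l)G_\Lambda(x_j,x_l)$ and a difference. We call these differences, and all the other $w_{A,E}$, \emph{remainders}. Remainders satisfy (\ref{remainder}), and a line is $O(r_A^{-2s_1})$, hence $O(\rho_j^{-s_1}\rho_l^{-s_1})$.

Expand the exponential into monomials in lines and remainders, and factor each monomial over the connected components of the family of its sets $A$. The relation between moments and cumulants shows that $\cum(V_1,\dots,V_n)$ is $\prod_j\E_\Lambda V_j$ times the sum of those monomials whose sets form a connected cover of $[n]$. The series converges absolutely, as it is part of an exponential series in finitely many bounded quantities.

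To get $\mathcal K$ we multiply by $\prod_j\hat F_j(k_j)$ and sum over the finitely many $k$ involved. Since $\E_\Lambda V_j$ is even in $k_j$, only monomials with the parity of $F_j$ in each $k_j$ survive. An odd index $j$ therefore belongs to a factor which is odd in $k_j$, and this supplies $\rho_j^{-s_1}$. An even index belongs either to a factor which is even in $k_j$ or to two factors which are odd in $k_j$. As $2s_1\ge s_2$, both cases supply $\rho_j^{-s_2}$. This proves $|\mathcal K|\lesssim P$.

Consider the monomials made of lines only, with exactly $q_j$ lines at each $j$. Their sum is $\mathcal K_0$, by the diagram formula and the identity
\[
\sum_k\hat F(k)(ik)^q\,\E_\Lambda e^{ik\theta_x}=\E_\Lambda F^{(q)}(\theta_x).
\]
Every other surviving monomial contains a remainder or has a surplus line at some $j$, and so gains a factor $\rho_j^{-\delta}$ for some $j$.

Let $d\ge5$. Then $s_2=d/2$ and $s_1\ge d/4+\delta$. A line ending at an even index $j$ need only supply $\rho_j^{-d/4}$ there. Hence every factor whose set $A$ contains an even index has $r_A^{-\delta}$ to spare. If all indices are even, connectedness gives $\prod r_A\ge r_{[n]}$. If both parities occur, one such set also contains an odd index $j$, and $r_A\ge\rho_j$.
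\end{proof}

For $V\ge2$, let $N_s(V)$ be $V^{1-s/d}$, $(V\log V)^{1/2}$ or $V^{1/2}$ according as $s<d/2$, $s=d/2$ or $s>d/2$. The next argument is familiar from moment estimates for Coulomb gases, see for instance \cite{JSW}.

\begin{lemma}\label{sum}
If $S\subset\Z^d$ has at most $V$ points and $u_1,\dots,u_n\ge0$, then
\[
\sum_{x\in S^n}\prod_j\rho_j^{-u_j}\lesssim\prod_jN_{u_j}(V).
\]
\end{lemma}

\begin{proof}
We have $\sup_x\sum_{y\in S}\<x-y\>^{-2u}\lesssim N_u(V)^2/V$. The Cauchy--Schwarz inequality gives
\[
\sup_x\sum_{y\in S}\<x-y\>^{-u}\lesssim N_u(V),\qquad\sum_{x,y\in S}\<x-y\>^{-u-v}\lesssim N_u(V)N_v(V).
\]
Send each $j$ to the index of the point nearest to $x_j$, breaking ties by a fixed order on unordered pairs. All cycles of this map have length two. For each of the finitely many maps, sum over the points off the cycles with the first bound, starting from the leaves. Then sum over the cycles with the second bound.
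\end{proof}

\subsection{Moment bounds}

\begin{lemma}\label{moments}
Write $[0,t]=\prod_i[0,t_i]$. For $p<\infty$ and $t,t'\in[0,1]^d$, uniformly in $L$,
\[
\|X_j^L(\1_{[0,t]}-\1_{[0,t']})\|_{L^p}\lesssim|t-t'|^{H_{q_j}}.
\]
\end{lemma}

\begin{proof}
Let $g$ be bounded by one and supported on at most $V$ sites. By Lemmas \ref{reduction} and \ref{sum}, the $n$-th cumulant of $\sum_xg(x)F_j(\theta_x)$ is $O(N_{s_{q_j}}(V)^n)$ for $n\geq 2$. If $d\ge5$ and $q_j=2$ it is $O(V^{n/2})$, because $r_{[n]}^{-\delta}\le\prod_i\rho_i^{-\delta/n}$. For $V\lesssim L^d$, the centred sum therefore has $L^p$ norm $O(\alpha_{q_j}(L)(V/L^d)^{H_{q_j}})$.

Put $\tau=|t-t'|$. The cell averages of $\1_{[0,t]}-\1_{[0,t']}$ are $O(\min(1,L\tau))$, and they vanish outside $O(L^d\max(\tau,L^{-1}))$ sites. The claim follows since $H_{q_j}\le1$.
\end{proof}

\subsection{Concluding the proof}

The limits are determined by their moments. For parts 1 and 3 it is therefore enough to prove convergence of the joint cumulants of order $n\ge2$.

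\medskip\noindent\textbf{Step 1, passage to the free field.}
Assume that $d\le4$ or that all indices are odd. Each exponent $s=s_{q_j}$ then satisfies $N_s(L^d)\asymp\alpha_{q_j}(L)$ and $N_{s+\delta}(L^d)=o(\alpha_{q_j}(L))$. By Lemmas \ref{reduction} and \ref{sum}, we may replace $\mathcal K$ by $\mathcal K_0$.

Let $\Phi_L(u)=L^{(d-2)/2}\phi_{[Lu]}$, where $[Lu]$ is the nearest lattice point. The replacement turns $X_j^L(f)$ into
\[
\frac{c_j\kappa^{q_j/2}}{q_j!}\,\wick{\Phi_L^{q_j}}(f),
\]
divided by $\sqrt{\log L}$ if $d=4$ and $q_j=2$. In part 3 the constant $c_j$ becomes a bounded function multiplying $f$, which tends to $c_j$ on $\B$ by Proposition~\ref{wick}(i). The covariance $\G_L(u,v)$ of $\Phi_L$ is $O((L^{-1}+|u-v|)^{2-d})$, and off the diagonal it tends to the covariance of $\Phi$. Dominated convergence now settles the cumulants with odd indices only.

\medskip\noindent\textbf{Step 2, the Rosenblatt case.}
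For $d=3$, dominated convergence shows that $\G_L$ converges in the Hilbert--Schmidt norm on bounded sets. All expressions (\ref{diagrams}) converge accordingly. This proves part 1 for $d=3$, and part 3.

\medskip\noindent\textbf{Step 3, the white noise cases and independence.}
Let $d=4$. On a bounded set, the operator norm of $\G_L$ is bounded, by Schur's test, and its squared Hilbert--Schmidt norm is $O(\log L)$. After normalisation, a cycle of length $n\ge3$ is $O((\log L)^{1-n/2})$, and a path with an interior vertex is $O((\log L)^{-1/2})$. Hence the limit is Gaussian, and its odd and even components are independent. From $G(0,x)\sim(4\pi^2|x|^2)^{-1}$ and the continuity of translations in $L^2$ we get
\[
\frac1{\log L}\iint f(u)g(v)\G_L(u,v)^2\,du\,dv\longrightarrow\frac1{8\pi^2}\int fg.
\]
The covariance of two even components thus tends to $c_ic_j\kappa^2(16\pi^2)^{-1}\int fg$, as required.

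Let $d\ge5$. If both parities occur, Lemmas \ref{reduction} and \ref{sum} bound the normalised cumulant by $CL^{-\delta}(\log L)^{n/2}$. If all indices are even, we treat separately the configurations with $r_{[n]}\le L^{1/12}$ and the others. Before normalisation this gives the bound
\[
CL^{d+nd/12}+CL^{-\delta/12}(L^d\log L)^{n/2},
\]
which is $o(L^{nd/2})$ for $n\ge3$. For $n=2$ we have $|\mathcal K|\lesssim\<x_1-x_2\>^{-d-\delta}$. The covariances are therefore summable, and continuity of translations gives the stated limit. This completes part 1.

\medskip\noindent\textbf{Step 4, H\"older norms.}
By Lemma~\ref{moments} and Kolmogorov's criterion, the norm of the $j$-th process in $C^{\gamma'}$ has bounded moments for every $\gamma'<H_{q_j}$. For $\gamma'>\gamma_j$ this space embeds compactly in $C^{\gamma_j}$. The processes are thus tight, and part 1 identifies their limit.\qed

\section{Appendix: The approximate Wick formula}

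We prove Proposition~\ref{wick} for cubes, with constants independent of the cube. The case $\Lambda=\Z^d$ follows by taking limits.

\subsection{The vortex expansion}

The representation in this subsection is due to Fr\"ohlich and Spencer \cite{FS}. See \cite{DW24} for a version close to ours.

A form on a box $\Lambda$ is an antisymmetric function on the oriented cells of $\Z^d$ of a given dimension, vanishing on the cells without a vertex in $\Lambda$. Let $\dd$ be the exterior derivative on these forms and $\dd^*$ its adjoint. We write $|\cdot|_p$ for the $\ell^p$ norm and $\<\cdot,\cdot\>$ for the inner product, and we locate an edge at its midpoint.

A closed integer form $\gamma$ of degree $1$ or $2$ on a box equals $\dd\n$ for an integer form $\n$ on the same box with $|\n|_\infty\le d|\gamma|_1$. Indeed, in one dimension summation from the left is a chain homotopy from the identity to a projection that vanishes in degree $0$. Taking tensor products gives a homotopy, with integer entries bounded by $d$, to a projection that vanishes in all degrees below $d$.

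Let $\Lambda$ be a cube. On $1$-forms define the commuting operators
\[
\Pi=I-\dd G_\Lambda\dd^*,\qquad Q=I-\tfrac1{4d}(\dd^*\dd+\dd\dd^*).
\]
The first is the orthogonal projection that annihilates gradients, and $0\le Q\le I$. For integers $1\le\ell\le\diam\Lambda$ set
\[
C_\infty=\Pi Q=\Pi-\tfrac1{4d}\dd^*\dd,\qquad C_\ell=\Pi Q(I-Q^{\ell^2})=\tfrac1{4d}\dd^*\dd\sum_{j=1}^{\ell^2}Q^j.
\]
Then $0\le C_\ell\le C_\infty\le I$. For these $\ell$, for $\ell=\infty$, and for $1<p<\infty$,
\begin{equation}\label{C}
\|C_\ell\|_{p\to p}\le C(d,p),\qquad|C_\ell(e,e')|\le C(d)\<e-e'\>^{-d}e^{-2c_0|e-e'|/\ell},
\end{equation}
where $c_0=c_0(d)\in(0,\frac14]$. To see this, extend forms by odd reflection to a torus of twice the size. The extension intertwines $\dd$ and $\dd^*$, and $Q$ becomes the lazy random walk acting on each component. Differences of order $j\ge1$ of the torus Green function are $O(\<z\>^{2-d-j})$. This bounds the kernel of $\Pi$ and, by the Calder\'on--Zygmund theorem, its $\ell^p$ norm. For finite $\ell$ we also use that on $\Z^d$ second differences of the kernel of $Q^j$ are $O(j^{-d/2-1}e^{-c|z|/\sqrt j})$, and we sum over $j$ and over the reflected images.

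Put $\sigma_x=\dd G_\Lambda(x,\cdot)$ and $b_x^u(e)=\<e-x\>^{-u}$. Then $\<\sigma_x,\sigma_y\>=G_\Lambda(x,y)$. The same reflection shows that $|\sigma_x|\lesssim b_x^{d-1}$, and that the differences of $\sigma_x$ within the cube are $O(b_x^d)$.

The Villain weight is $\sum_\n\exp(-\frac\beta2|\dd\theta+2\pi\n|_2^2)$, summed over integer $1$-forms. Two forms with the same $\Gamma=\dd\n$ differ by an integer gradient, and the sum over these gradients unfolds $\theta$ to $\R^\Lambda$. Gaussian integration then shows that $\E_\Lambda\exp(i\sum_jk_j\theta_{x_j})$ is proportional to
\begin{equation}\label{gas}
e^{-|\sigma|_2^2/2\beta}\sum_\Gamma\exp\big(-2\pi^2\beta|\Pi\n|_2^2+2\pi i\<\n,\sigma\>\big),\qquad\sigma=\sum_jk_j\sigma_{x_j}.
\end{equation}
Here $\Gamma$ runs over closed integer $2$-forms and $\n$ is any integer solution of $\dd\n=\Gamma$.

Call two plaquettes adjacent if they lie in a common $3$-cell. Each $\Gamma$ splits into closed forms $\gamma$ with connected supports, the polymers. Let $\mathcal N(\gamma)$ be the set of integer solutions of $\dd\n=\gamma$ with $|\n|_\infty\le d|\gamma|_1$ which are forms on the intersection of $\Lambda$ with the smallest box containing $\gamma$. It is finite and non-empty. For a real $1$-form $X$, give $\gamma$ the activity
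\[
\frac{e^{-b|\gamma|_2^2}}{|\mathcal N(\gamma)|}\sum_{\n\in\mathcal N(\gamma)}e^{2\pi i\<\n,X\>},\qquad b=\frac{\pi^2\beta}{2d}.
\]
Let $\Xi(X)$ be the sum over $\Gamma$ of the product of the activities of its polymers. Since $|\Pi\n|_2^2=\<\n,C_\infty\n\>+|\Gamma|_2^2/4d$, the sum in (\ref{gas}) is $\E\,\Xi(\sigma+\psi_\infty)$. Here and below, $\psi_\ell$ is a centred Gaussian $1$-form with covariance $\beta C_\ell$.

At most $C^s$ polymers with $|\gamma|_1=s$ contain a given plaquette, and $|\gamma|_2^2\ge|\gamma|_1$. For large $\beta$ the cluster expansion \cite{KP} therefore converges uniformly in $X$. Using the symmetry $\gamma\mapsto-\gamma$, it gives
\[
U(X):=\log\Xi(X)=\sum_\CC a_\CC\cos(2\pi\<\n_\CC,X\>).
\]
The sum is over clusters $\CC$ together with a choice of $\n\in\mathcal N(\gamma)$ for each of their polymers, and $\n_\CC$ is the sum of the chosen forms. With $|\CC|=\sum_{\gamma\in\CC}|\gamma|_1$, the form $\n_\CC$ is supported within distance $C|\CC|$ of each plaquette of $\CC$, and $|\n_\CC|_1\le C|\CC|^{d+1}$. For any fixed $M$ and large $\beta$, the sum of $|a_\CC|e^{M|\CC|}$ over the clusters containing a given plaquette is at most $\varepsilon=e^{-b/3}$. Taking $M=M(d)$ large, we obtain for all $j\ge1$ and all $e_1$
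\begin{equation}\label{U}
\sum_{e_2,\dots,e_j}e^{\diam\{e_1,\dots,e_j\}}\|\partial_{e_1}\cdots\partial_{e_j}U\|_\infty\le C(d,j)\,\varepsilon.
\end{equation}
If $U'$ belongs to a cube $\Lambda'\supset\Lambda$, the clusters contained in $\Lambda$ cancel in $U'-U$. For this difference the left side of (\ref{U}) is therefore $O(e^{-\dist(e_1,\Lambda^c)})$.

For arbitrary real $1$-forms $\sigma$, define the even functions
\[
W_\ell(\sigma)=\log\frac{\E e^{U(\sigma+\psi_\ell)}}{\E e^{U(\psi_\ell)}},\qquad W=W_\infty,\qquad\W(\sigma)=W(\sigma)-\frac{|\sigma|_2^2}{2\beta}.
\]
We have shown that
\begin{equation}\label{rep}
\E_\Lambda\exp\Big(i\sum_jk_j\theta_{x_j}\Big)=\exp\W\Big(\sum_jk_j\sigma_{x_j}\Big).
\end{equation}

\subsection{Derivative bounds}

We differentiate a Langevin equation, in the spirit of the Helffer--Sj\"ostrand method of \cite{NS}. The idea of controlling the resulting Neumann series by weighted Calder\'on--Zygmund estimates is taken from \cite{CS,CF}.

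Let $K=K_\ell$ be the operator with kernel $\<e-e'\>^{\delta-d}e^{-c_0|e-e'|/\ell}$. For finite $\ell$ its row sums are $O(\ell^\delta)$. Given $1$-forms $h_1,\dots,h_n$, define recursively
\begin{equation}\label{M}
M_{\{j\}}=M_j=K|h_j|,\qquad M_A=K\sum_{\emptyset\ne B\subsetneq A}M_BM_{A\setminus B}.
\end{equation}

\begin{lemma}\label{der}
Let $\beta$ be large. Uniformly in $\sigma$, $\Lambda$ and $\ell$, we have $|\partial_eW_\ell|\lesssim1$, $\|D^2W_\ell\|_{2\to2}\le C(d)\varepsilon$ and
\[
|D^nW_\ell(\sigma)[h_1,\dots,h_n]|\lesssim\<|h_n|,M_{[n-1]}\>.
\]
The last bound holds for all $n\ge2$ if $\ell=\infty$, and for $2\le n\le4$ otherwise.
\end{lemma}

For $n=3$ the right side is a multiple of $\sum_eM_1M_2M_3$. For $n=4$ it is a multiple of the sum of $\<M_1M_2,K(M_3M_4)\>$ over the three pairings. The Hessian bound shows that (\ref{rep}) is bounded away from zero uniformly in $\Lambda$. In particular $m>0$.

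\begin{proof}
Fix an edge $e_0$, and let $p=2d/\delta$ and $\omega=1/K(\cdot,e_0)$. We first show that $C_\ell$ is bounded for the norm $|\omega h|_p$, with a constant depending only on $d$. Take $e_0$ as the origin. Conjugation by the exponential factor of $\omega$ changes the kernel by at most $C\ell^{-1}\<e-e'\>^{1-d}e^{-c_0|e-e'|/\ell}$, which has bounded row and column sums. The conjugated kernel is still $O(\<e-e'\>^{-d})$. For the power weight we follow Stein \cite{St}. Conjugation by $\<e\>^{d-\delta}$ changes the kernel by at most a constant times
\[
\<e'\>^{-d},\qquad\<e\>^{-1}\<e-e'\>^{1-d},\qquad\<e\>^{-\delta}\<e'\>^{\delta-d}
\]
in the regions where $\<e\>/\<e'\>$ lies in $(0,\frac12)$, $[\frac12,2]$ and $(2,\infty)$ respectively. The middle kernel has bounded row and column sums. The other two are bounded on $\ell^p$ by Hardy's inequalities, since $d/p<\delta$. By (\ref{U}), the operator $D^2U(X)$ has norm at most $C(d)\varepsilon$, both for $|\omega h|_p$ and for $|h|_2$. We take $\beta$ so large that $\beta C_\ell D^2U(X)$ has norm at most $\frac12$ in both.

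Let $\zeta$ be the stationary Ornstein--Uhlenbeck process with covariance $e^{-|t-t'|}\beta C_\ell$, and write $(JY)_t=\beta C_\ell\int_0^\infty e^{-s}Y_{t-s}\,ds$. By contraction, the equation
\begin{equation}\label{langevin}
X=\sigma+\zeta+J\,DU(X)
\end{equation}
has a unique solution with $X-\zeta$ bounded, and this solution is smooth in $\sigma$. The process $X-\sigma$ is a stationary solution of a finite dimensional Langevin equation on the range of $C_\ell$. Its marginal is thus the law of $\psi_\ell$ tilted by $e^{U(\sigma+\psi_\ell)}$, and $DW_\ell(\sigma)=\E\,DU(X_0)$.

Let $X_A$ be the derivative of $X$ in the directions $h_j$, $j\in A$. Then
\[
(I-JD^2U(X))X_{\{j\}}=h_j,\qquad(I-JD^2U(X))X_A=JS_A\quad(|A|\ge2).
\]
Here $S_A$ is the sum of $D^{|\pi|+1}U(X)[\,\cdot\,,(X_B)_{B\in\pi}]$ over the partitions $\pi$ of $A$ into at least two blocks. The Neumann series in $\ell^2$ gives the bound on the Hessian.

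If $Y_t$ is supported on $e_0$ and bounded by one, the Neumann series in the weighted norm shows that $(I-JD^2U(X))^{-1}$ maps both $Y$ and $JY$ to functions which are $O(K(\cdot,e_0))$ at all times. By linearity, $|X_{\{j\}}|\lesssim M_j$ and $|X_A|\lesssim K\sup_t|S_{A,t}|$.

Each $M_B$ satisfies $M_B(e')\le\<e-e'\>^de^{c_0|e-e'|/\ell}M_B(e)$. For $n$ in the stated range, the weight in (\ref{U}) absorbs these factors. Also, $M_BM_{B'}\le M_{B\cup B'}$ for disjoint sets. Induction now gives $|S_A|\lesssim\sum_BM_BM_{A\setminus B}$ and
\begin{equation}\label{XA}
\sup_t|X_{A,t}|\lesssim M_A.
\end{equation}
The derivative of $DU(X)$ is $S_A+D^2U(X)X_A$, with $S_A=0$ for singletons, so it obeys the same bound.
\end{proof}

We shall use three elementary inequalities, in which $r=\<x-y\>$:
\begin{equation}\label{conv}
\begin{gathered}
\sum_eb_x^ub_y^v\lesssim r^{d-u-v}\quad(u,v<d<u+v),\qquad\sum_eb_x^ub_y^v\lesssim r^{-u}\quad(0<u<d<v),\\
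b_x^ub_y^v\lesssim r^{\delta-u}b_y^{v+\delta}+r^{\delta-v}b_x^{u+\delta}\quad(u,v\ge\delta).
\end{gathered}
\end{equation}
The first implies $Kb_x^u\lesssim b_x^{u-\delta}$ for $\delta<u<d$.

\subsection{Terms with at least three points}

We prove (iii) for $|A|\ge3$. The term $w_{A,E}$ is obtained from $\W(\sum_{j\in A}k_j\sigma_{x_j})$ by taking a symmetric first difference at zero in each $k_j$, $j\notin E$, and a symmetric second difference in each $k_j$, $j\in E$. It is therefore bounded by a derivative of $W$ in which $\sigma_{x_j}$ occurs once for $j\in A\setminus E$ and twice for $j\in E$. Choose $i\in A$ with $\rho_i$ minimal, and apply Lemma~\ref{der} with $\sigma_{x_i}$ as the last direction.

We follow the recursion (\ref{M}). Each direction with index $j$ starts as a \emph{profile} $b_{x_j}^{u}$ with $u=d-1-\delta$. If the two profiles with index $j$ meet, they give $K(b_{x_j}^{2d-2-2\delta})\lesssim b_{x_j}^{d-2\delta}$, a profile which carries both directions. If profiles with different indices $j,l$ meet, (\ref{conv}) gives
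\[
K(b_{x_j}^ub_{x_l}^v)\lesssim\<x_j-x_l\>^{\delta-u}b_{x_l}^v+\<x_j-x_l\>^{\delta-v}b_{x_j}^u.
\]
In the first term we say that the profile at $j$ has become an \emph{arrow} from $j$ to $l$ with exponent $u-\delta$, and similarly in the second. Finally, the one remaining profile $b_{x_j}^u$ is summed against $b_{x_i}^{d-1}$. This gives a constant if $j=i$, and otherwise an arrow from $j$ to $i$ with exponent $u-1$.

The bound is thus a finite sum of products of arrows, and in each product the arrows connect $A$. We lower every exponent by $\delta$, which extracts the factor $r_A^{-\delta}$. Every direction with index $j\ne i$ is carried by an arrow leaving $j$. The exponents of these arrows therefore add up to at least $d-1-4\delta$ if $j\notin E$, and to at least $d-4\delta$ if $j\in E$, except that the final arrow may lower one of these totals by $1$.

An arrow leaving $j$ has length at least $\rho_j$. We take out $\rho_j^{-s_1}$ or $\rho_j^{-s_2}$, as (\ref{remainder}) requires. Each $j\ne i$ is left with an exponent of at least $d/2-4\delta$, or $d/2-1-4\delta>0$ for the exceptional index. There are at least two such indices, and $\rho_j\ge\rho_i$. What remains is therefore at most $\rho_i^{-(d-1-8\delta)}\le\rho_i^{-d/2}$. This proves (\ref{remainder}).

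\subsection{Separating two scales}

Let $\ell$ be finite and $\bar C=C_\infty-C_\ell=\Pi Q^{\ell^2+1}$. This operator annihilates gradients, and $\bar C(e,e)\le Q^{\ell^2}(e,e)\lesssim\ell^{-d}$. Let $\nu$ be the law of a centred Gaussian form $Y$ with covariance $\beta\bar C$, tilted by $e^{W_\ell(Y)}$. Then $\nu$ is symmetric and
\begin{equation}\label{two}
e^{W(\sigma)}=\E_\nu e^{W_\ell(\sigma+Y)-W_\ell(Y)}.
\end{equation}
Write $Y=(\beta\bar C)^{1/2}y$. By Lemma~\ref{der}, for large $\beta$ the negative logarithm of the density of $y$ has Hessian at least $\frac12$. The Brascamp--Lieb inequality and Gaussian concentration for uniformly log-concave measures give
\begin{equation}\label{BL}
\var_\nu g(Y)\le2\beta\,\E_\nu\<Dg,\bar CDg\>,\qquad\|Y(e)\|_{L^p(\nu)}\lesssim\sqrt p\,\ell^{-d/2}\quad(p\geq 1).
\end{equation}

\begin{lemma}\label{local}
Let $W_\ell'$ belong to a cube $\Lambda'\supset\Lambda$. Uniformly in $\sigma$,
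\[
|\partial_{e_0}(W'_\ell-W_\ell)|+\sum_{e_1}|\partial_{e_0}\partial_{e_1}(W'_\ell-W_\ell)|\lesssim\ell\,e^{-c\dist(e_0,\Lambda^c)/\ell}.
\]
\end{lemma}

\begin{proof}
Extend $C_\ell$ by zero, and interpolate linearly between $(U,C_\ell)$ and $(U',C_\ell')$. The bounds (\ref{C}) and (\ref{U}) persist, and hence so do Lemma~\ref{der} and (\ref{XA}). By Gaussian integration by parts, the interpolated function $W^t$ satisfies, up to a term independent of $\sigma$,
\[
\partial_tW^t=\E(U'-U)(X_0)+\frac\beta2\sum_{e,e'}(C'_\ell-C_\ell)(e,e')\big(\partial_e\partial_{e'}W^t+\partial_eW^t\partial_{e'}W^t\big),
\]
where $X$ solves the interpolated equation (\ref{langevin}). The derivatives of $U'-U$ at $e$ decay like $e^{-\dist(e,\Lambda^c)}$. By the method of images,
\[
\sum_{e'}|C'_\ell-C_\ell|(e,e')\lesssim\ell^\delta e^{-c\dist(e,\Lambda^c)/\ell}.
\]

Apply $\partial_{e_0}$ to the formula for $\partial_tW^t$, and possibly one more derivative in a direction bounded by one. In the product term we may assume by symmetry that $\partial_{e_0}$ falls on $\partial_eW^t$. We use (\ref{XA}) for the first term, and Lemma~\ref{der} with $\partial_e$ last for the others. In (\ref{M}) we bound every branch not containing $e_0$ by its supremum. The result is at most
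\[
C\ell^{4\delta}\sum_eK^3(e,e_0)\,e^{-c\dist(e,\Lambda^c)/\ell}\lesssim\ell^{7\delta}e^{-c\dist(e_0,\Lambda^c)/\ell},
\]
provided $c\le c_0/2$. It remains to integrate over $t$.
\end{proof}

For a $1$-form $h$ extended by zero to $\Z^d$, let $\nabla h$ be the family of first differences of its components.

\begin{lemma}\label{hom}
There is $\lambda=\lambda(d,\beta)$ with $|\lambda|\le C(d)\varepsilon$ such that, for every cube $\Lambda$, every gradient $h$ of a function supported in $\Lambda$, and every $1\le\ell\le\diam\Lambda$,
\[
|D^2W(0)h-\lambda h|_2\lesssim\ell^{-1}|h|_2+\ell^2|\nabla h|_2.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{local}, the kernel $D^2W_\ell(0)$ has a limit $T_\ell$ as $\Lambda\uparrow\Z^d$, independent of the sequence of cubes. It is $O(K)$ and commutes with all symmetries of the lattice. It therefore acts on constant $1$-forms as a scalar $\lambda_\ell$, and $|\lambda_\ell|\le\|T_\ell\|_{2\to2}\le C(d)\varepsilon$. Comparing $h$ near each edge with a constant form gives
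\[
|T_\ell h-\lambda_\ell h|_2\lesssim\ell^{1+\delta}|\nabla h|_2.
\]
By Lemma~\ref{local} and the Cauchy--Schwarz inequality,
\[
|(D^2W_\ell(0)-T_\ell)h|_2^2\lesssim\ell^2\sum_ee^{-c\dist(e,\Lambda^c)/\ell}h(e)^2\lesssim\ell^4|\nabla h|_2^2.
\]
In the last step we wrote $h(e)$ as a sum of differences along the segment to the nearest face. Next, Lemma~\ref{der} bounds $(D^2W_\ell(Y)-D^2W_\ell(0))h$ pointwise by $CK(K|Y|\cdot K|h|)$. By (\ref{BL}), its $\ell^2$ norm is $O(\ell^{3\delta-d/2}|h|_2)$ in $L^2(\nu)$. Hence $Z=D^2W_\ell(Y)h-\lambda_\ell h$ satisfies
\[
(\E_\nu|Z|_2^2)^{1/2}\lesssim\ell^{-1}|h|_2+\ell^2|\nabla h|_2.
\]

Differentiating (\ref{two}) twice gives, for any $1$-form $h'$,
\[
\<h',D^2W(0)h-\lambda_\ell h\>=\E_\nu\<h',Z\>+\cov_\nu\big(DW_\ell(Y)[h],DW_\ell(Y)[h']\big).
\]
Since $\bar Ch=0$, (\ref{BL}) bounds the variance of $DW_\ell(Y)[h]$ by $2\beta\E_\nu|Z|_2^2$. The variance of $DW_\ell(Y)[h']$ is $O(|h'|_2^2)$. This proves the lemma with $\lambda_\ell$ in place of $\lambda$. In large cubes there are gradients with $|\nabla h|_2/|h|_2$ arbitrarily small, so $|\lambda_\ell-\lambda_{\ell'}|\lesssim1/\ell$ for $\ell'\ge\ell$. We take $\lambda=\lim_{\ell\to\infty}\lambda_\ell$.
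\end{proof}

We define $\kappa=\beta^{-1}-\lambda$. It is positive for large $\beta$.

\subsection{Terms with one or two points}

Let $r=\dist(x,\Lambda^c)$ for a one-point term and $r=\<x-y\>$ for a two-point term. All terms are bounded, so we may assume that $r$ is large. Put
\[
\eta=\frac1{4d^2}=4d\delta,\qquad R=r^{1-\eta}.
\]
Let $\chi$ be a cutoff, smooth on the scale $R$, which equals one within distance $R/2$ of $x$ and vanishes beyond distance $R$. Split $\sigma_x=a_x+a_x'$, where $a_x=\dd(\chi G_\Lambda(x,\cdot))$. Both parts are gradients, and
\begin{equation}\label{split}
|a_x|\lesssim b_x^{d-1},\quad|a_x|_1\lesssim R,\quad|a'_x(e)|\lesssim(R+|e-x|)^{1-d},\quad|\nabla a_x'|_2\lesssim R^{(1-d)/2}.
\end{equation}
The last bound includes the jump across the boundary of $\Lambda$.

\medskip\noindent\textbf{Step 1, the far part.}
Let $g=(D^2W(0)-\lambda)a_x'$. Lemma~\ref{der} gives $|g|_\infty\lesssim R^{1-d+\delta}$. Lemma~\ref{hom} with $\ell=\lfloor R^{1/6}\rfloor$ gives $|g|_2\lesssim R^{1-d/2-1/6}$. For any site $z$ we use the first bound within distance $R_1=R^{1-1/(3d)}$ of $z$, and the second bound outside. This yields
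\begin{equation}\label{far}
\<b_z^{d-1},|g|\>\lesssim R_1|g|_\infty+R_1^{1-d/2}|g|_2\lesssim R^{2-d-1/(4d)}\le r^{2-d-\eta}.
\end{equation}

\noindent\textbf{Step 2, the near part.}
From now on $\ell=\lfloor r^{1-\delta}\rfloor$. For a form $a$ with $|a|_1\lesssim R$, put
\[
I_a(Y)=W_\ell(a+Y)-W_\ell(a)-W_\ell(Y),\qquad\Theta_a=\tfrac12\big(e^{I_a(Y)}+e^{I_a(-Y)}\big)-1.
\]
Note that $I_{-a}(Y)=I_a(-Y)$. By Lemma~\ref{der},
\[
|I_a(Y)|\lesssim\<K_\ell|a|,|Y|\>,\qquad|I_a(Y)+I_a(-Y)|\lesssim\<K_\ell|a|,(K_\ell|Y|)^2\>.
\]
By (\ref{BL}), the first quantity is sub-Gaussian on the scale $R\ell^{\delta-d/2}\lesssim1$, and the second is $O(R\ell^{3\delta-d})$ in $L^2(\nu)$. We expand the exponentials to second order. Together with (\ref{two}) and the symmetry of $\nu$, this gives
\begin{equation}\label{near}
\|\Theta_a\|_{L^2(\nu)}\lesssim R^2\ell^{3\delta-d}\lesssim r^{2-d-\eta},\qquad e^{W(a)}=e^{W_\ell(a)}(1+\E_\nu\Theta_a).
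\end{equation}

\noindent\textbf{Step 3, proof of (i).}
We have $DW(0)=0$ and $\sum_e(K_\infty|a_x'|)(K_\infty b_x^{d-1})^2\lesssim R^{1-d+\delta}$. Taylor's formula and Lemma~\ref{der} therefore give
\[
W(k\sigma_x)-W(ka_x)=k^2\<a_x+\tfrac12a_x',D^2W(0)a'_x\>+O(R^{1-d+\delta}).
\]
By (\ref{far}) we may replace $D^2W(0)$ by $\lambda$, and we obtain
\begin{equation}\label{one}
\W(k\sigma_x)=-\tfrac12\kappa k^2G_\Lambda(x,x)+W(ka_x)-\tfrac12\lambda k^2|a_x|_2^2+O(r^{2-d-\eta}).
\end{equation}
Now take a cube $\Lambda'\supset\Lambda$ and keep the same $a_x$. The function $(G_{\Lambda'}-G_\Lambda)(x,\cdot)$ is harmonic and $O(r^{2-d})$ in $\Lambda$, so the new far part still satisfies (\ref{split}). Hence (\ref{one}) holds for $\Lambda'$ as well. By (\ref{near}) and Lemma~\ref{local}, the two values of $W(ka_x)$ differ by $O(r^{2-d-\eta})$. We subtract the two identities and let $\Lambda'\uparrow\Z^d$.

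\medskip\noindent\textbf{Step 4, proof of (ii).}
Write $w(a,\tilde a)=W(a+\tilde a)-W(a)-W(\tilde a)$. By (\ref{rep}), the full two-point term for the charges $k,l$ at $x,y$ is
\[
-\beta^{-1}klG_\Lambda(x,y)+w(k\sigma_x,l\sigma_y).
\]
By Lemma~\ref{der} and (\ref{conv}), the third derivatives in the directions $(\sigma_x,\sigma_x,\sigma_y)$ and $(\sigma_x,\sigma_y,\sigma_y)$ are $O(r^{1-d+\delta})$. Thus
\[
w(k\sigma_x,l\sigma_y)=kl\<\sigma_y,D^2W(0)\sigma_x\>+O(r^{1-d+\delta}).
\]
In $\<\sigma_y,(D^2W(0)-\lambda)\sigma_x\>$, the near part of $\sigma_x$ contributes $O(Rr^{1-d+\delta})$ and the far part is bounded by (\ref{far}). The full two-point term is therefore $-\kappa klG_\Lambda(x,y)+O(r^{2-d-\delta})$, and so is its odd part.

\medskip\noindent\textbf{Step 5, proof of (iii) for two points.}
The terms with $|E|=1$ vanish because $\W$ is even. The term with $E=A$ is $\frac12v(k\sigma_x,l\sigma_y)$, where
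\[
v(a,\tilde a)=w(a,\tilde a)+w(a,-\tilde a).
\]
Since $s_2\le d-2$, it suffices to bound this term by $Cr^{4-2d-\delta}$.

We first remove the far parts. The function $v$ is symmetric and even in each argument, and its Hessian in the first argument is a second difference of $D^2W$. So $v(k\sigma_x,l\sigma_y)-v(ka_x,l\sigma_y)$ is bounded by fourth derivatives of $W$ in directions dominated by $|a_x'|$, $b_x^{d-1}$, $b_y^{d-1}$ and $b_y^{d-1}$. We have $|a'_x|\lesssim R^{2-d}b_x^1$. With $u=d-1-\delta$, Lemma~\ref{der} and (\ref{conv}) bound these derivatives by a constant times
\[
R^{2-d}\Big(\<b_x^{d-2\delta},K_\infty b_y^{2u}\>+\<b_x^{1-\delta}b_y^u,K_\infty(b_x^ub_y^u)\>\Big)\lesssim R^{2-d}r^{4\delta-d}\le r^{3-2d}.
\]
The same argument then replaces $\sigma_y$ by $a_y$.

Let $a=ka_x$ and $\tilde a=la_y$. Their supports are at least $r/2$ apart. By Lemma~\ref{der}, uniformly in $Y$,
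\[
W_\ell(a+\tilde a+Y)-W_\ell(a+Y)-W_\ell(\tilde a+Y)+W_\ell(Y)=O(e^{-cr^\delta}).
\]
We insert this in (\ref{two}), average over the four choices of signs $\pm a,\pm\tilde a$, and use (\ref{near}):
\[
\frac{e^{w(a,\tilde a)}+e^{w(a,-\tilde a)}}2=1+\frac{\cov_\nu(\Theta_a,\Theta_{\tilde a})}{(1+\E_\nu\Theta_a)(1+\E_\nu\Theta_{\tilde a})}+O(e^{-cr^\delta})=1+O(r^{4-2d-2\eta}).
\]
Lemma~\ref{der} also gives $|w(a,\pm\tilde a)|\lesssim R^2r^{\delta-d}\le r^{2-d-\eta}$. Expanding the left side, we conclude that $v(a,\tilde a)=O(r^{4-2d-2\eta})$. The proof of Proposition~\ref{wick} is complete.\qed

\end{document}
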